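\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\yes}{\mathrm{yes}}

\begin{document}

\title{First-order sentences in torsion-free hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the universal theory of the class of torsion-free hyperbolic groups is undecidable, and that no algorithm decides whether a finitely presented group has a non-trivial torsion-free hyperbolic quotient.
\end{abstract}

\section{Introduction}

The universal theory of a free group is decidable by \cite{Mak}, and its full elementary theory by \cite{KM}. The universal theory of each individual torsion-free hyperbolic group is also decidable, see \cite{Dah}. Kharlampovich, Miasnikov and Sklinos \cite{KMS} showed that random groups of density $d<1/2$ almost surely satisfy exactly the sentences of a non-abelian free group. The case of universal sentences is due to \cite{KS} for $d<1/16$ and to \cite{Mas} for $d<1/2$. These random groups are torsion-free and hyperbolic. In this sense one can decide whether a sentence holds in \emph{almost all} torsion-free hyperbolic groups.

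This leaves Tarski's decision problem for the class itself: can one decide whether a sentence holds in \emph{all} torsion-free hyperbolic groups? For finite relational structures both questions have classical answers. The almost sure theory is decidable \cite{Fag}, and the theory of all finite structures is not \cite{Tr}.

Osin \cite{Os09} observed that the universal theory of hyperbolic groups is undecidable when torsion is allowed. This rests on the undecidability of the universal theory of finite groups \cite{Slo}, and says nothing about torsion-free groups. To our knowledge the torsion-free case has remained open. The obstacle is that the usual groups simulating a machine have large commuting subgroups, which collapse in a torsion-free hyperbolic image.

We prove the following results.

\begin{theorem}\label{main}
The universal theory of the class of torsion-free hyperbolic groups is undecidable, and is not even recursively enumerable. The universal theory of every larger class of groups is undecidable as well.
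\end{theorem}

Bridson and Wilton \cite{BW} proved that one cannot decide whether a finitely presented group has a non-trivial finite quotient. The next theorem is the analogue for torsion-free hyperbolic quotients. Two disjoint sets of integers are \emph{recursively inseparable} if no recursive set contains one and misses the other.

\begin{theorem}\label{quot}
There is a computable sequence of finite presentations of perfect groups $G_n$ such that the sets
$$\{n: G_n=1\},\qquad \{n: G_n\text{ has a non-trivial torsion-free hyperbolic quotient}\}$$
are recursively inseparable.
\end{theorem}

Recent examples, such as those of \cite{LM}, show that a universal sentence of free groups can fail in a torsion-free hyperbolic group for subtle reasons. Theorem \ref{quot} implies that such sentences cannot be recognised.

\begin{cor}\label{random}
There is a computable sequence of universal sentences, each almost surely true in random groups of every density $d<1/2$, for which no algorithm decides whether the $n$-th sentence holds in all torsion-free hyperbolic groups.
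\end{cor}

We simulate a two-counter machine in the kernel $K$ of a map $\lambda$ from a small cancellation group onto $\Z^2$. The two counters give a point of $\Z^2$, and a step of the machine says that if certain elements of $K$ die, then so does another one. A halting computation is recorded in a small cancellation quotient of a finite index subgroup containing $K$. The relations of $K$ come in infinite $\Z^2$-orbits, so they cannot be listed in a sentence. The following embedding theorem removes this difficulty without losing the hyperbolic images.

\begin{theorem}\label{embed}
Let $P$ be a finitely presented group and $\lambda:P\to\Z^2$ an epimorphism. There are a finitely presented group $G\geq P$ and an epimorphism $\chi:G\to\Z^2$ extending $\lambda$ with the following properties.

1. The kernel of $\chi$ is finitely presented.

2. Let $p\geq1$, and let $\varphi$ be a homomorphism from $\lambda^{-1}(p\Z^2)$ to a torsion-free hyperbolic group $Q$. Then $\varphi$ extends to a homomorphism from $\chi^{-1}(p\Z^2)$ to some torsion-free hyperbolic group $H\geq Q$.
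\end{theorem}

The group $G$ comes from a finite quotient of a right-angled building by deleting the centres of the chambers. Several earlier ideas enter. We use the Morse theory of \cite{BB}, which Brady \cite{Br} applied to subgroups of hyperbolic groups. Our height function is a variant of the legal systems of Jankiewicz, Norin and Wise \cite{JNW}. Branching at vertices whose links are not simply connected is the method of Leary \cite{Lea}, used for hyperbolic groups in \cite{KV}. Counter machines appear in this subject already in \cite{Slo}. The point of our construction is that $G$ has a map to $\Z^2$ which vanishes on $P$ and whose finiteness properties survive perturbation. We can therefore add $\lambda$ to a large multiple of it.

\section{Preliminary results}

Let $G$ be the fundamental group of a finite connected complex $Y$, and let $\psi:G\to\R$ be a non-zero homomorphism. Choose a continuous function $h$ on the universal cover $\widetilde Y$ with $h(gy)=h(y)+\psi(g)$. We write $\psi\in\Sigma^2(G)$ if for every $t$ there is $t'\leq t$ such that every map of $S^0$ or $S^1$ into $\{h\geq t\}$ is null-homotopic in $\{h\geq t'\}$. This does not depend on $Y$ or $h$, and is invariant under multiplying $\psi$ by a positive number.

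\begin{theorem}\label{renz} (Renz \cite{Re}; see also \cite{BR,BG})

1. The set $\Sigma^2(G)$ is open in $\mathrm{Hom}(G,\R)\setminus\{0\}$.

2. Let $\chi:G\to\Z^2$ be an epimorphism. If $\theta\chi\in\Sigma^2(G)$ for every non-zero homomorphism $\theta:\Z^2\to\R$, then $\ker\chi$ is finitely presented.
\end{theorem}

A simplicial complex is \emph{flag-no-square} if every clique spans a simplex and every cycle of length four has a diagonal. The Davis complex of a finite flag complex $L$ is a cube complex in which every vertex has link $L$. Each of its cubes has a type, which is a simplex of $L$ or $\emptyset$. A graph is \emph{fine} if each edge lies in finitely many embedded cycles of each length.

\begin{theorem}\label{curv}
1. (\cite[4.2.C]{Gr}, \cite[Appendix I.6]{Dav}) Let $L$ be a finite flag-no-square complex. If the cubes of its Davis complex are replaced by regular hyperbolic cubes of a sufficiently small common side length, the result is CAT$(-1)$. In particular, the link $\Lambda_\sigma$ of a cube of type $\sigma$ is CAT$(1)$.

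2. (\cite[III.$\mathcal C$.4.17--4.18]{BH}) Consider a complex of groups over a finite connected piecewise hyperbolic complex. Suppose that the link of every vertex in its local development is CAT$(1)$. Then the local groups embed in the fundamental group, and the simply connected development is a complete CAT$(-1)$ space.

3. (\cite{Bow}, \cite[Corollary 2.41]{Os06}) Suppose that a group acts on a connected fine hyperbolic graph with finitely many orbits of edges, trivial edge stabilisers and hyperbolic vertex stabilisers. Then it is hyperbolic relative to the infinite vertex stabilisers, and hence is hyperbolic.
\end{theorem}

\begin{theorem}\label{sc}
1. (\cite[Chapter V]{LS}, \cite{Pan}) Let $F$ be a finitely generated free group with word length, or a free product of two torsion-free hyperbolic groups with syllable length. Let $R\subset F$ be a finite set, containing no proper powers, whose symmetrisation satisfies $C'(1/8)$. Then $F/\langle\!\langle R\rangle\!\rangle$ is torsion-free and hyperbolic, and elements of length one have non-trivial images in it.

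2. (\cite{Ol}) Let $H$ be a torsion-free hyperbolic group, $H_0$ a non-cyclic subgroup and $\Omega\subset H$ a finite set. There is an epimorphism from $H$ to a non-cyclic torsion-free hyperbolic group which is injective on $\Omega$ and surjective on $H_0$.
\end{theorem}

\section{Simulation of a machine in a kernel}\label{machine}

A two-counter machine has finitely many states, including an initial state $q_0$ and two halting states, yes and no. Each non-halting state $q$ has one instruction, of one of two kinds:
\begin{itemize}
\item add $1$ to counter $i$ and go to $q'$;
\item if counter $i$ is zero go to $q'$, and otherwise subtract $1$ from it and go to $q''$.
\end{itemize}
Let $A$ (respectively $B$) be the set of $n$ for which the machine, started with counters $(n,0)$, halts in the state yes (respectively no). These machines simulate Turing machines \cite{Min}, so we can fix one for which $A$ and $B$ are recursively inseparable.

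Let $S$ consist of the states and four further symbols $Z_1,Z_2,N_1,N_2$. Think of $Z_i$ and $N_i$ as saying that counter $i$ is zero and non-zero. A \emph{rule} is a tuple $(s,s';s'',e)$ with $s,s',s''\in S$ and $e\in\{0,\pm e_1,\pm e_2\}\subset\Z^2$. We use the following finite list of rules, where $i=1,2$:
\begin{itemize}
\item $(q,q;q',e_i)$ and $(q,q;N_i,e_i)$ for each instruction of the first kind on counter $i$;
\item $(q,Z_i;q',0)$ and $(q,N_i;q'',-e_i)$ for each instruction of the second kind on counter $i$;
\item $(Z_i,Z_i;Z_i,\pm e_{3-i})$, $(N_i,N_i;N_i,\pm e_{3-i})$ and $(\yes,\yes;\yes,\pm e_i)$.
\end{itemize}
A subset $D$ of $S\times\Z^2$ or of $S\times(\Z/p)^2$ is \emph{closed} if, for each rule and each $z$,
$$(s,z),(s',z)\in D\quad\Longrightarrow\quad(s'',z+e)\in D.$$
Put
$$I_n=\{(q_0,ne_1),(Z_1,0),(Z_2,0)\}\cup\{(N_1,je_1):1\leq j\leq n\}.$$

\begin{lemma}\label{closed}
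If $n\in A$, every closed subset of $S\times\Z^2$ containing $I_n$ contains $(\yes,0)$. If $n\in B$, then for some $p$ there is a closed subset of $S\times(\Z/p)^2$ which contains the image of $I_n$ and does not contain $(\yes,0)$.
\end{lemma}

\begin{proof}
Let $D\supset I_n$ be closed. It contains $(Z_i,z)$ whenever $z_i=0$. By induction on time, if the machine reaches the state $q$ with counters $z$, then $D$ contains $(q,z)$ and all $(N_i,z')$ with $1\leq z'_i\leq z_i$. If $n\in A$, then $D$ contains some $(\yes,z)$, and hence $(\yes,0)$.

If $n\in B$, take $p\geq3$ greater than all counter values in the computation. Let $D$ consist of the configurations $(q,z)$ of the computation, all $(Z_i,z)$ with $z_i=0$ in $\Z/p$, and all $(N_i,z)$ with $z_i\neq0$ in $\Z/p$. Along the computation a counter vanishes modulo $p$ only when it is zero. So the only rules that apply to a configuration are those describing the actual next step, and $D$ is closed.
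\end{proof}

Define a group $P$ as follows. Its generators are $a$, $b$, letters $x_s$ for $s\in S$, and letters $k_{\rho,j}$ for each rule $\rho$ and $1\leq j\leq18$. For $z\in\Z^2$ put $t_z=a^{z_1}b^{z_2}$. Each rule $\rho=(s,s';s'',e)$ gives the relation
\begin{equation}\label{rel}
t_e\,x_{s''}\,t_e^{-1}=\prod_{j=1}^{18}k_{\rho,j}\,y_j\,k_{\rho,j}^{-1},
\qquad y_j=\begin{cases}x_s,& j\text{ odd},\\ x_{s'},& j\text{ even}.\end{cases}
\end{equation}
Let $\lambda:P\to\Z^2$ send $a,b$ to $e_1,e_2$ and the other generators to $0$. Put
$$K=\ker\lambda,\qquad x_s(z)=t_zx_st_z^{-1},\qquad U_n=\{x_s(z):(s,z)\in I_n\},\qquad w=x_{\yes}.$$

\begin{prop}\label{gadget}
1. If $n\in A$, then $w$ lies in the normal closure of $U_n$ in $K$.

2. If $n\in B$, there are $p\geq1$, a torsion-free hyperbolic group $Q$ and a homomorphism $\varphi:\lambda^{-1}(p\Z^2)\to Q$ which kills $U_n$ and does not kill $w$.
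\end{prop}

\begin{proof}
1. Let $N$ be this normal closure. Conjugate (\ref{rel}) by $t_z$. The left side becomes a $K$-conjugate of $x_{s''}(z+e)$, since $t_zt_et_{z+e}^{-1}\in K$. The right side becomes a product of $K$-conjugates of $x_s(z)$ and $x_{s'}(z)$. Hence $\{(s,z):x_s(z)\in N\}$ is closed, and Lemma \ref{closed} applies.

2. Take $p$ and $D$ from Lemma \ref{closed}. Consider the cover of the presentation complex of $P$ corresponding to $\lambda^{-1}(p\Z^2)$. Its vertex set is $(\Z/p)^2$, and at each vertex $z$ it has loops $x_{s,z}$ and $k_{\rho,j,z}$. Identify all vertices, and collapse the loops $x_{s,z}$ with $(s,z)\in D$. This gives a finitely presented group $Q$ and a homomorphism $\varphi$ which kills $U_n$. It sends $w$ to the generator $x_{\yes,0}$. By Theorem \ref{sc} it suffices to check small cancellation for $Q$.

Consider the relator given by a rule $\rho=(s,s';s'',e)$ at $z$. If $(s,z)$ and $(s',z)$ both lie in $D$, then so does $(s'',z+e)$. The relator then reduces to the empty word, and we discard it. Otherwise it reduces to a cyclically reduced word $r$ made of blocks. At least nine blocks have the form $kyk^{-1}$. Their letters $k$ are distinct and occur in no other relator. There is at most one further block, of the form $\tau x^{-1}\tau^{-1}$ with $|\tau|\leq1$. Thus $|r|\geq27$, and $r$ is not a proper power.

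Such a letter $k$ occurs with exponent $+1$ once in $r$ and once in $r^{-1}$. These two occurrences are followed by $y$ and $y^{-1}$ respectively. They are also preceded by different letters, coming from the two blocks adjacent to $kyk^{-1}$. So a piece containing $k^{\pm1}$ has length one. Any other piece has length at most $3$. Since $3<27/8$, condition $C'(1/8)$ holds.
\end{proof}

\section{Finitely presented kernels}

This section proves Theorem \ref{embed}. From now on $P$ and $\lambda$ are arbitrary.

\subsection{The chamber}

For a simplex $\sigma$ of a complex $L$, let $L-\sigma$ be the full subcomplex on the vertices outside $\sigma$. We put $L-\emptyset=L$.

\begin{lemma}\label{L}
There is a finite connected flag-no-square $2$-complex $L$ with $\pi_1L\cong P$ such that, for every simplex $\sigma$, the complex $L-\sigma$ is connected and $\pi_1(L-\sigma)\to\pi_1L$ is an isomorphism.
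\end{lemma}

\begin{proof}
Let $T$ be the $2$-skeleton of a combinatorial triangulation of a closed connected $4$-manifold with fundamental group $P$. For a simplex $\rho$ of $T$, let $T_\rho$ consist of the simplices not containing $\rho$. It is the $2$-skeleton of the manifold with an open ball removed. So $T_\rho$ is connected and $\pi_1T_\rho\to\pi_1T$ is an isomorphism.

Let $L$ be Dranishnikov's subdivision of $T$ \cite{Dr,PS}, which we recall. A triangle $\tau=v_1v_2v_3$ receives edge midpoints $m_{ij}$ and interior vertices $p_1,p_2,p_3$. It is cut into the ten triangles
$$v_im_{ij}p_i,\qquad m_{ij}p_ip_j,\qquad p_1p_2p_3.$$
The subdivided triangle is isomorphic to a full subcomplex of the icosahedron, so it is flag-no-square. It is also full in $L$. A cycle of $L$ with no interior vertex of a triangle has length at least six. A clique containing $p_i$ lies in $\tau$. A square through $p_i$ which has no diagonal and leaves $\tau$ would have the form $p_i,m_{ij},x,m_{ik}$. But all common neighbours of $m_{ij}$ and $m_{ik}$ lie in $\tau$. Hence $L$ is flag-no-square.

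Let $\sigma$ be a simplex of $L$. Each of its vertices lies in the interior of a simplex of $T$, and these simplices are totally ordered by inclusion. Let $\rho$ be the smallest of them. Then $T_\rho\subset L-\sigma$. We claim that for each simplex $\tau$ of $T$ the inclusion
$$T_\rho\cap\tau\ \subset\ (L-\sigma)\cap\tau$$
is a homotopy equivalence. Note that the right side is a deformation retract of $\tau\setminus\sigma$.

If $\tau\not\supset\rho$, both sides equal $\tau$. If $\tau=\rho$, the left side is $\partial\tau$, and $\sigma\cap\tau$ is a simplex in the interior of $\tau$. So the right side deformation retracts to $\partial\tau$. If $\tau\supsetneq\rho$, the left side is a point or an arc. In this case $\sigma\cap\tau$ is a simplex meeting $\partial\tau$ in a non-empty face, so $\tau\setminus\sigma$ is contractible too.

This proves the claim. By the gluing lemma, applied inductively over the simplices of $T$, the inclusion $T_\rho\subset L-\sigma$ is a homotopy equivalence.
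\end{proof}

\subsection{The group $G$ and a cocycle}

Let $V$ be the vertex set of $L$, with a fixed linear order. Write $u\nsim v$ if $u$ and $v$ are distinct and not adjacent. For $v\in V$ let $C_v$ be the finite set of tuples
$$c_v=\big(\alpha_v,(\beta_{vu})_{u\nsim v}\big),\qquad \alpha_v\in\Z/3,\quad\beta_{vu}\in\Z/2.$$
Put $C=\prod_{v\in V}C_v$. Say that $v$ is \emph{active} at $c\in C$ if, for all $u\nsim v$,
$$\beta_{vu}-\beta_{uv}=\begin{cases}1,&u<v,\\0,&u>v.\end{cases}$$
Let $\epsilon_0=(1,0)$, $\epsilon_1=(0,1)$ and $\epsilon_2=(-1,-1)$. Define $\eta_v(c)=\epsilon_{\alpha_v}$ if $v$ is active at $c$, and $\eta_v(c)=0$ otherwise. The following properties are immediate.

\begin{enumerate}
\item[(a)] The value $\eta_v(c)$ depends only on $c_v$ and on the $c_u$ with $u\nsim v$.
\item[(b)] If $c_v$ varies and the other coordinates are fixed, $\eta_v(c)$ takes each of the values $\epsilon_0,\epsilon_1,\epsilon_2$.
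\item[(c)] Two vertices $u\nsim v$ are never both active at $c$. Since $L$ is flag, the active vertices span a simplex, or there are none.
\end{enumerate}

Consider the pairs $(\sigma,\gamma)$, where $\sigma$ is a non-empty simplex of $L$ and $\gamma\in\prod_{v\notin\sigma}C_v$. Put $(\sigma,\gamma)\leq(\sigma',\gamma')$ if $\sigma\subset\sigma'$ and $\gamma'$ is a restriction of $\gamma$. Let $Y$ be the order complex of this poset. We call $\sigma$ the \emph{type} of the vertex $(\sigma,\gamma)$.

For $c\in C$, the vertices $(\sigma,c|_{V\setminus\sigma})$ span a copy $L_c$ of the barycentric subdivision $L'$. We call it a \emph{chamber}. The chambers cover $Y$, and a simplex lies in a chamber if and only if its least vertex does. Chambers that differ in one coordinate meet, so $Y$ is connected. The type map $r:Y\to L'$ restricts to an isomorphism on each chamber.

Put $G=\pi_1Y$, and identify $P$ with the fundamental group of a base chamber. Then $r_*:G\to P$ is a retraction, and every chamber is $\pi_1$-injective.

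Give the edge from $(\sigma,\gamma)$ to a larger vertex $(\sigma',\gamma')$ the value
$$-\sum_{v\in\sigma'\setminus\sigma}\eta_v(\gamma)\in\Z^2.$$
This is defined by (a), because each $v\in\sigma'\setminus\sigma$ is adjacent to all vertices of $\sigma$. On $L_c$ this cochain is the coboundary of $\sigma\mapsto-\sum_{v\in\sigma}\eta_v(c)$. It is therefore a cocycle on $Y$. It defines a homomorphism $\omega:G\to\Z^2$ with $\omega(P)=0$.

\subsection{Finite presentation of the kernel}

\begin{prop}\label{morse}
For every non-zero homomorphism $\theta:\Z^2\to\R$, the character $\theta\omega$ is non-zero and belongs to $\Sigma^2(G)$.
\end{prop}

\begin{proof}
A chamber of $\widetilde Y$ will mean a component of the preimage of some $L_c$. Each is a copy of the universal cover of $L'$. The lifted cocycle is the coboundary of a $\Z^2$-valued function $h$ on the vertices of $\widetilde Y$, and $h(gy)=h(y)+\omega(g)$. If $E$ is a chamber over $L_c$ and $y\in E$ has type $\sigma$, then
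$$h(E):=h(y)+\sum_{v\in\sigma}\eta_v(c)$$
does not depend on $y$.

Let $\delta>0$ be smaller than every non-zero difference between the numbers $0$, $\theta(\epsilon_0)$, $\theta(\epsilon_1)$, $\theta(\epsilon_2)$. Choose injective functions $\kappa_v:C_v\to[0,\delta)$, and put
$$g_v(c)=\theta(\eta_v(c))+\kappa_v(c_v),\qquad f(E)=\theta(h(E))+\sum_{v\in V}\kappa_v(c_v).$$
We call $f(E)$ the height of $E$.

With the other coordinates fixed, $g_v$ is an injective function of $c_v$. Let $\sigma(c)$ be the set of $v$ for which $c_v$ maximises this function. Since $\epsilon_0+\epsilon_1+\epsilon_2=0$ and $\theta\neq0$, some $\theta(\epsilon_i)$ is positive. By (b), every $v\in\sigma(c)$ is therefore active at $c$. By (c), $\sigma(c)$ is a simplex or is empty.

Let $y\in\widetilde Y$ be a vertex of type $\sigma$. The chambers through $y$ correspond to the choices of $(c_v)_{v\in\sigma}$, and their heights are
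$$\text{constant}+\sum_{v\in\sigma}g_v(c).$$
By (a), the summand $g_v$ depends on only one of the varying coordinates, namely $c_v$. So there is a unique highest chamber through $y$. It is higher than each of the others by at least some $\varepsilon>0$, which is independent of $y$ because $Y$ is finite. Moreover, a chamber $E$ over $L_c$ is the highest at $y$ if and only if $\sigma\subset\sigma(c)$.

Say that a simplex of $\widetilde Y$ is \emph{owned} by the highest chamber containing it. This is the highest chamber through its least vertex. For $E$ over $L_c$, the simplices of $E$ not owned by $E$ form a subcomplex $E^+$. It is the preimage of the full subcomplex of $L'$ on the simplices $\sigma\not\subset\sigma(c)$. The poset map $\sigma\mapsto\sigma\setminus\sigma(c)$ gives a deformation retraction of that subcomplex onto $(L-\sigma(c))'$. By Lemma \ref{L}, $E^+$ is non-empty, connected and simply connected.

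In particular, every chamber meets one that is higher by at least $\varepsilon$. So $f$ is unbounded. If $\theta\omega$ were zero, $f$ would be $G$-invariant and would take finitely many values. Hence $\theta\omega\neq0$.

Let $Y_t$ be the union of the chambers of height at least $t$. Suppose that $t-\varepsilon\leq t'<t$, and let $E$ be a chamber with $t'\leq f(E)<t$. A simplex of $E^+$ has an owner of height at least $t'+\varepsilon\geq t$, so it lies in $Y_t$. A simplex owned by $E$ does not lie in $Y_t$, and has no other owner. Thus $Y_{t'}$ is obtained from $Y_t$ by attaching each such $E$ along $E^+$, with no other identifications.

Both $E$ and $E^+$ are connected and simply connected. By van Kampen's theorem, $Y_t\to Y_{t'}$ is a bijection on components and an isomorphism on their fundamental groups. Iterating and passing to the union, the same holds for $Y_t\to\widetilde Y$. Hence every $Y_t$ is connected and simply connected.

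Finally, extend $\theta h$ affinely over the simplices. There is a constant $b$ such that $|\theta h-f(E)|\leq b$ on every chamber $E$. So
$$\{\theta h\geq t\}\subset Y_{t-b}\subset\{\theta h\geq t-2b\},$$
and $\theta\omega\in\Sigma^2(G)$.
\end{proof}

As $\theta$ ranges over the unit circle in $\mathrm{Hom}(\Z^2,\R)$, the characters $\theta\omega$ form a compact subset of the open set $\Sigma^2(G)$. Hence, for a large integer $N$, all the characters $\theta\omega+N^{-1}\theta\lambda r_*$ belong to $\Sigma^2(G)$. Define
$$\chi=N\omega+\lambda r_*:G\to\Z^2.$$
Its restriction to $P$ is $\lambda$, so it is onto. By Theorem \ref{renz}, $\ker\chi$ is finitely presented. This is part 1 of Theorem \ref{embed}.

\subsection{Extension of homomorphisms}\label{ext}

Put $G_p=\chi^{-1}(p\Z^2)$ and $P_p=\lambda^{-1}(p\Z^2)=P\cap G_p$. Let $\varphi:P_p\to Q$ be as in part 2 of Theorem \ref{embed}. Let $X$ be the finite cover of $Y$ with fundamental group $G_p$. Its chambers are the components of the preimages of the $L_c$. The base chamber $E_0$ has fundamental group $P_p$.

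Form $\widehat X$ by attaching a cone to each chamber of $X$. Give each apex the type $\emptyset$, and regard it as smaller than the vertices of its chamber. Then $\widehat X$ is again the order complex of a finite poset. Let $o$ be the apex over $E_0$.

\medskip\noindent\emph{The metric.}
Take a simplex of $\widehat X$ with types $\sigma_0\subset\dots\subset\sigma_k$. Consider a regular hyperbolic cube with directions indexed by $\sigma_k$ and with the side length of Theorem \ref{curv}. Its faces through a fixed corner are indexed by the subsets of $\sigma_k$. Metrize our simplex as the geodesic simplex spanned by the centres of the faces $\sigma_0,\dots,\sigma_k$. These metrics agree on common faces.

Let $y$ be a vertex of type $\sigma\neq\emptyset$. By the reflection symmetries of the cube, the directions from $y$ to smaller vertices are orthogonal to the directions to larger ones. The former make up the spherical join of the discrete sets $C_v$, $v\in\sigma$. The latter make up $\Lambda_\sigma$. So the link of $y$ is a spherical join of CAT$(1)$ spaces, and is CAT$(1)$ by \cite[II.3.15]{BH}.

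The link of an apex is a covering space of $\Lambda_\emptyset$. Every covering space of $\Lambda_\emptyset$ is CAT$(1)$ by \cite[II.5.4]{BH}. Indeed, it satisfies the link condition, and a closed geodesic of length less than $2\pi$ in it would project to a closed local geodesic of the same length in $\Lambda_\emptyset$.

\medskip\noindent\emph{The group $H$.}
The homomorphism $\varphi$ defines a principal $Q$-covering $E_\varphi\to E_0$, which need not be connected. The group $Q$ acts on the cone over $E_\varphi$, preserving types and acting freely away from the apex. The quotient is a complex of groups over the cone on $E_0$. Its local group at $o$ is $Q$, and its other local groups are trivial. Extend it over $\widehat X$ by trivial groups, and let $H$ be its fundamental group.

The inclusion $X\subset\widehat X$ induces a homomorphism $G_p\to H$. On $P_p$ it is the composite of $\varphi$ with the natural map $Q\to H$. In the local developments, the link of $o$ is $E_\varphi$, a covering space of $\Lambda_\emptyset$, and the other links are those of $\widehat X$. By Theorem \ref{curv}, $Q$ embeds in $H$, and $H$ acts on a complete CAT$(-1)$ complex $\Delta$ with quotient $\widehat X$.

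The action preserves types. The stabiliser of a point is trivial unless the point lies over $o$, in which case it is conjugate to $Q$. A finite subgroup of $H$ fixes a point of $\Delta$, so $H$ is torsion-free.

\medskip\noindent\emph{Hyperbolicity.}
The intervals of our poset are Boolean lattices, so they give $\Delta$ the structure of a cube complex. The link of a vertex is either a covering of $L$, or the join of some discrete sets with the link of a simplex in $L$. These complexes are flag, and $\Delta$ is simply connected. So $\Delta$ is a CAT$(0)$ cube complex.

Let $\mathcal G$ be its $1$-skeleton. Only finitely many shapes of cells occur, so $\mathcal G$ is quasi-isometric to $\Delta$ with its CAT$(-1)$ metric, and is therefore hyperbolic. Every edge of $\mathcal G$ has an endpoint of non-empty type, whose link is finite. Hence every edge has trivial stabiliser and lies in finitely many squares.

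In a CAT$(0)$ cube complex, a closed edge path of length $m$ bounds a diagram with at most $m^2$ squares (see \cite[\S4]{Sag}). If the path is an embedded cycle, the diagram is a disc. Its squares are then joined to any given edge of the cycle by chains of at most $m^2$ squares, in which consecutive squares share an edge. So each edge lies in finitely many embedded cycles of length $m$, and $\mathcal G$ is fine.

By Theorem \ref{curv}, $H$ is hyperbolic. This completes the proof of Theorem \ref{embed}.

\section{Undecidability}

Apply Theorem \ref{embed} to the pair $(P,\lambda)$ of Section \ref{machine}, and put $M=\ker\chi$. Fix a finite presentation $M=\langle g_1,\dots,g_m\mid R\rangle$. The group $M$ contains $K$, and hence $w$ and the sets $U_n$. Words in the $g_i$ representing the elements of $U_n$ can be computed from $n$, by enumerating equalities in the finitely presented group $G$. Put $M_n=M/\langle\!\langle U_n\rangle\!\rangle$.

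\begin{prop}\label{key}
If $n\in A$, then $w=1$ in $M_n$. If $n\in B$, there is a homomorphism from $M_n$ to a torsion-free hyperbolic group which does not kill $w$.
\end{prop}

\begin{proof}
The first statement follows from Proposition \ref{gadget}, since $K\leq M$. For the second, take $p$ and $\varphi$ from Proposition \ref{gadget}, and extend $\varphi$ to $\chi^{-1}(p\Z^2)\to H$ by Theorem \ref{embed}. The domain contains $M$. The restriction to $M$ kills $U_n$, and it does not kill $w$ because $Q$ embeds in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the universal sentence
$$\Phi_n:\qquad\forall g_1\dots\forall g_m\ \Big(\bigwedge_{u\in R\cup U_n}u(g_1,\dots,g_m)=1\ \longrightarrow\ w(g_1,\dots,g_m)=1\Big).$$
If $n\in A$, it holds in all groups. If $n\in B$, it fails in a torsion-free hyperbolic group. Deciding the universal theory of any class containing the torsion-free hyperbolic groups would therefore separate $A$ from $B$.

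Presentations of hyperbolic groups can be enumerated together with a hyperbolicity constant \cite{Pap}. Given this constant one can solve the word problem. One can also test for torsion, since every finite subgroup is conjugate into a ball of known radius \cite[III.$\Gamma$.3.2]{BH}. So the universal sentences that fail in some torsion-free hyperbolic group form a recursively enumerable set. This set is not recursive, so its complement is not recursively enumerable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
Let $t$ be a new letter. For each $y\in\{g_1,\dots,g_m,t\}$ choose integers $l_1(y),\dots,l_{19}(y)$, so that all the chosen integers are distinct powers of $10$ greater than $1$. Put $l_{20}(y)=-\sum_{j\leq19}l_j(y)$. Let $G_n$ be the quotient of $M_n*\langle t\rangle$ by the relations
\begin{equation}\label{ar}
y=w\,t^{l_1(y)}\,w^{-1}\,t^{l_2(y)}\cdots w\,t^{l_{19}(y)}\,w^{-1}\,t^{l_{20}(y)}.
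\end{equation}
The exponent sums of $w$ and of $t$ on the right are zero, so $G_n$ is perfect. If $n\in A$, then $w=1$, and $G_n$ is trivial.

Suppose that $n\in B$, and map $M_n$ to a torsion-free hyperbolic group $H$ in which $w\neq1$. Consider the relators given by (\ref{ar}) in $H*\langle t\rangle$. After cyclic reduction each has at least $38$ syllables. The exponents of $t$ in it are $l_2(y),\dots,l_{19}(y)$, together with one of the following:
\begin{itemize}
\item $l_1(y)$ and $l_{20}(y)-1$, if $y=t$;
\item $l_1(y)+l_{20}(y)$, if $y\neq t$ and $y=w$ in $H$;
\item $l_1(y)$ and $l_{20}(y)$, otherwise.
\end{itemize}
Their decimal expansions show that all these exponents, over all relators, are non-zero and have distinct absolute values. So no relator is a proper power. Also, a complete $t$-syllable determines the relator, its orientation and the position in it. Hence a piece has no $t$-syllable in its interior, and has at most three syllables. Thus $C'(1/8)$ holds.

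By Theorem \ref{sc}, the quotient $H'$ of $H*\langle t\rangle$ by these relators is torsion-free and hyperbolic, and $w\neq1$ in $H'$. The image of $G_n$ in $H'$ is non-trivial and perfect, so it is not cyclic. By part 2 of Theorem \ref{sc}, it maps onto a non-cyclic torsion-free hyperbolic group.

The two sets in Theorem \ref{quot} are disjoint and contain $A$ and $B$ respectively. They are therefore recursively inseparable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Take the universal sentence saying that every tuple which satisfies the defining relations of $G_n$ is trivial. It holds in free groups, because $G_n$ is perfect. By \cite{KMS} (the universal case \cite{KS,Mas} suffices), it holds almost surely at every density $d<1/2$. It holds in all groups if $n\in A$, and fails in a torsion-free hyperbolic group if $n\in B$.
\end{proof}

\section{Appendix: On other classes of groups}

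\noindent\emph{Virtually special groups.}
The group $Q$ in Proposition \ref{gadget} is a $C'(1/6)$ group, so it is virtually special by \cite{Wi,Ag}. In Section \ref{ext}, the hyperbolic group $H$ acts cocompactly on a CAT$(0)$ cube complex. Its cell stabilisers are trivial or conjugate to $Q$, and $Q$ is quasiconvex because it is peripheral. A hyperbolic group acting cocompactly on a CAT$(0)$ cube complex with quasiconvex, virtually special cell stabilisers is virtually special \cite[Theorem D]{GM}. So for $n\in B$ the sentence $\Phi_n$ fails in a virtually special group. The universal theory therefore remains undecidable for the classes of torsion-free hyperbolic groups that are cubulated, linear or residually finite.

\medskip\noindent\emph{Generic groups in the sense of Baire.}
Osin \cite{Os21} proved a zero-one law for limits of hyperbolic groups, in which ``almost all'' refers to Baire category. In contrast with the density model, the generic theory in this sense is undecidable.

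\begin{cor}
Let $k\geq2$, and let $\mathcal H_k$ be the closure of the set of non-cyclic torsion-free hyperbolic groups in the space of $k$-generated marked groups. The groups in a comeagre subset of $\mathcal H_k$ have the same universal theory as the class of all torsion-free hyperbolic groups. In particular, their universal theory is undecidable.
\end{cor}

\begin{proof}
The failure of a universal sentence is an open condition on marked groups. So a universal sentence true in all torsion-free hyperbolic groups holds throughout $\mathcal H_k$.

Suppose that a universal sentence fails in a torsion-free hyperbolic group $H$, and let $H_0\in\mathcal H_k$ be non-cyclic, torsion-free and hyperbolic. Apply part 2 of Theorem \ref{sc} to the subgroup $H_0$ of $H_0*H$. Let $\Omega$ contain a large ball of $H_0$, together with the values of all terms of the sentence at a counterexample in $H$. The resulting quotient is a marked group close to $H_0$ in which the sentence fails. Hence the sentence fails on an open dense subset of $\mathcal H_k$. It remains to intersect these countably many subsets.
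\end{proof}

\end{document}
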